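\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{remark}
\newtheorem{remar}[prop]{Remark}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\EE}{\mathcal E}
\newcommand{\ww}{\underline{\omega}}
\newcommand{\w}{\mathbf w}
\newcommand{\n}{\mathbf n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\pp}{\mathfrak p}
\newcommand{\mm}{\mathfrak m}
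\newcommand{\br}[1]{\llbracket #1\rrbracket}

\title{On the special fibres in the Breuil--M\'ezard conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We compare, as closed subschemes, the special fibres of potentially semi-stable deformation rings of a two dimensional representation of $G_{\Qp}$, $p\ge5$. Up to a bounded error they are nested according to the dimension of the type. If the representation has scalar endomorphisms, they do not change when wild ramification is traded for Hodge--Tate weight.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p\ge5$ and a finite extension $L/\Qp$, which we enlarge when necessary. Write $\OO$, $\varpi$ and $k$ for its integers, a uniformizer and its residue field. Let $\varepsilon$ be the cyclotomic character, of Hodge--Tate weight $1$, and let $\omega$ be its reduction. Let $\rho:G_{\Qp}\to\GL_2(k)$ be continuous, with framed deformation ring $R^\square_\rho$.

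A $p$-adic Hodge type for $\rho$ consists of integers $\w=(a,b)$ with $a<b$, an inertial type $\tau$, and a lift $\psi$ of $\det\rho$ equal to $\varepsilon^{a+b}\det\tau$ on inertia. Kisin \cite{Ki1} constructs the reduced $\OO$-flat quotient $R^{\square,\psi}_\rho(\w,\tau)$ which classifies potentially semi-stable lifts of this type. We study the closed subscheme
$$Z_\rho(\w,\tau):=\Spec R^{\square,\psi}_\rho(\w,\tau)/(\varpi)\subset\Spec R^\square_\rho/(\varpi).$$
Twisting the type by a character congruent to $1$ does not affect it, so it is independent of $\psi$.

Let $\sigma(\tau)$ be Henniart's representation of $K=\GL_2(\Zp)$, see \cite{BM}; for scalar $\tau$ it is a twist of the Steinberg representation. Put
$$\sigma(\w,\tau)=\sigma(\tau)\otimes\Sym^{b-a-1}L^2\otimes{\det}^a,\qquad d(\w,\tau)=\dim\sigma(\w,\tau).$$
A bar denotes semi-simplified reduction. The main theorem of Pa\v{s}k\=unas \cite{Pa} expresses the \emph{cycle} of $Z_\rho(\w,\tau)$ linearly in terms of $\overline{\sigma(\w,\tau)}$, when $\End(\rho)=k$. As $d(\w,\tau)$ grows, the schemes $Z_\rho(\w,\tau)$ are ever larger thickenings of finitely many fixed components, and the cycle records only their generic lengths. Our result concerns the thickenings themselves.

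Let $E(\tau)=\Qp$ if $\tau$ is scalar, and let $E(\tau)=\Qp\times\Qp$ if $\tau$ is a non-scalar principal series type. A supercuspidal $\tau$ extends to a representation induced from a quadratic field $E(\tau)$. This field is unique if $\tau$ is irreducible, and otherwise we take the unramified one.

\begin{thm}\label{main}
Let $(\w,\tau,\psi)$ and $(\w',\tau',\psi')$ be $p$-adic Hodge types for $\rho$.
\begin{itemize}
\item[(i)] If $d(\w',\tau')\ge d(\w,\tau)+(p-1)(p+7)$, then $Z_\rho(\w,\tau)$ is a closed subscheme of $Z_\rho(\w',\tau')$.
\item[(ii)] Suppose that $\End_{G_{\Qp}}(\rho)=k$, or that $\tau$ is supercuspidal. If
$$E(\tau)=E(\tau'),\qquad d(\w,\tau)=d(\w',\tau'),\qquad\bar\tau\otimes\omega^a\cong\bar\tau'\otimes\omega^{a'},$$
then $Z_\rho(\w,\tau)=Z_\rho(\w',\tau')$ as closed subschemes.
\end{itemize}
Moreover, there are an irreducible $\rho$ and two types such that $\overline{\sigma(\w,\tau)}\cong\overline{\sigma(\w',\tau')}$ but $Z_\rho(\w,\tau)\ne Z_\rho(\w',\tau')$.
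\end{thm}

Part (i) has no hypothesis on $\rho$, and the two inertial types may be unrelated. To illustrate (ii), suppose that $E(\tau)$ is split or unramified and that $\bar\tau$ is not scalar. Let $\tau^t$ be the tame type with the same reduction, so that $\dim\sigma(\tau)=p^n\dim\sigma(\tau^t)$ for some $n$. Then
$$Z_\rho((a,b),\tau)=Z_\rho\bigl((a,a+p^n(b-a)),\tau^t\bigr).$$
The last assertion of the theorem shows that the literal scheme-theoretic form of the Breuil--M\'ezard conjecture is false.

The conjecture was made in \cite{BM}, and its formulation with cycles is due to Emerton--Gee \cite{EG1}. For $\GL_2(\Qp)$ it is known by the work of Kisin \cite{Ki2}, Pa\v{s}k\=unas \cite{Pa}, Hu--Tan \cite{HT} and Tung \cite{Tu}. Beyond cycles, Hu--Pa\v{s}k\=unas \cite{HP} and Bao \cite{Ba1} prove that certain of the rings are Cohen--Macaulay. An \cite{An} counts their components for wild principal series types and generic reducible $\rho$. Emerton--Gee--Pan--Zhu \cite{EGPZ} compare special fibres of different types up to nilpotents. Bao \cite{Ba2} has used computations to look for a ``horizontal'' conjecture relating different crystalline weights. We know of no earlier comparison in unbounded weight and conductor which retains the nilpotents.

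We describe the special fibres by lattices in the local field of the Igusa curve at a supersingular point, taken modulo $p$-th powers. The lattices stable under the automorphisms of the formal group are classified by two integers, and this rigidity is the source of the theorem. We patch coherent cohomology as in Calegari--Geraghty \cite{CG}. The use of $q$-expansions to recover a deformation ring from a patched module appears in \cite{Ca} and \cite{Ba1}. The view of the kernel of $U_p$ as part of a Kirillov model is developed by Howe \cite{Ho}, the restriction to supersingular points goes back to Serre \cite{Se}, and we modify vector bundles in the manner of Langton \cite{La}.

Our argument is global and uses modularity lifting theorems which depend on the conjecture, so it does not reprove the conjecture. If $\tau$ is not scalar then the rings above are the potentially crystalline ones. We have not been able to prove the analogue of (i) for the smaller crystalline rings attached to scalar $\tau$, nor to prove (ii) for principal series types when $\End(\rho)\neq k$.

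The lattices are classified in \S\ref{lattices} and attached to types in \S\ref{bundles}. In \S\ref{setup} we relate them to deformation rings. Principal series types need the further analysis of \S\ref{polygons}, and the theorem is proved in \S\ref{proof}.

\section{Generalities on stable lattices}\label{lattices}

\subsection{The Igusa curve at a supersingular point}
Let $\FF=\bar k$, and let $\mathbb G/\Fp$ be the formal group of dimension one and height two whose Frobenius satisfies $\Pi^2=p$. Let $\GG$ be the automorphism group of $\mathbb G_\FF$, and let $\mu\subset\GG$ be the standard cyclic subgroup of order $p^2-1$. The universal deformation of $\mathbb G$ lives over $W(\FF)\br u$. We choose $u$ and a generator $s$ of the Hodge bundle $\ww$ to be $\mu$-eigenvectors defined over $\Zp$, such that the Hasse invariant is $us^{p-1}$, see \cite{GH}.

Setting the Hasse invariant equal to $1$ gives a field with an action of $\GG$,
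$$\LL=\FF((s^{-1}))=\bigoplus_{j\bmod p-1}\LL_j,\qquad u=s^{1-p},\qquad \ww^j=s^j\FF\br u\subset\LL_j.$$
Let $z$ be the character by which $\mu$ acts on $s$. Then $z^{p+1}$ extends to $\GG$ through the reduced norm, and $(l)$ denotes the twist by its $l$-th power. The \emph{leading exponent} of a series is the largest power of $s$ in it, and ``eigenvector'' always refers to $\mu$.

The operator $\theta=q\,d/dq$ is a derivation of $\LL$ with $\theta^p=\theta$. It maps $\LL_j(1)$ equivariantly to $\LL_{j+2}$, and $\theta(s)$ has leading exponent $p+2$, see \cite{Ka}. Its kernel consists of the $p$-th powers, and $\LL=\theta\LL\oplus\Ker\theta$. Put $\KK=\LL/\Ker\theta=\bigoplus\KK_j$, so that $\theta^{p-1}=1$ on $\KK$. Let $W_e$ be the image of $\ww^e$ in $\KK$.

The exponents occurring in $\KK$ are the integers prime to $p$. We write them as
$$e=pm+(p+1)r=:(m,r),\qquad1\le r\le p-1,$$
and read the second coordinate modulo $p-1$. We have the following.
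\begin{itemize}
\item[(E1)] The exponents of $\KK_j$ form two \emph{chains}, in which the successor of $e=(m,r)$ is $e^-=(m-2,r+1)$. Adding $(p-1)/2$ to $r$ exchanges the chains. If $r\ne p-1$ then $e^-=e-(p-1)$, and otherwise $e^-=e-(p+2)(p-1)$. Thus $z^{e^-}=z^ez^{1-p}$.
\item[(E2)] The next smaller exponent congruent to $(m,r)$ modulo $p^2-1$ is $(m-p-1,r+1)$. It lies on the other chain.
\item[(E3)] The exponent $e-p(p-1)=(m-p+1,r)$ lies on the other chain.
\item[(E4)] If an eigenvector $f\in\KK$ has leading exponent $(m,r)$, then $\theta f$ has leading exponent $(m,r+1)$.
\end{itemize}
The first three are direct computations. For (E4), $\theta$ raises exponents by at most $p+1$, so it does not increase $m$ on eigenvectors. Since $\theta^{p-1}=1$, it preserves $m$.

\begin{lem}\label{g}
There is an element $g$ of the pro-$p$ Sylow subgroup of $\GG$ such that $g(s)/s\equiv(1+\kappa u)^{p-1}\pmod{u^{p+1}}$ with $\kappa\ne0$.
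\end{lem}
\begin{proof}
Take $g=1+\Pi$ and put $y=g(s)/s$. Over $\FF[u]/(u^2)$ the de Rham cohomology is the constant extension of the Dieudonn\'e module modulo $p$. By the Kodaira--Spencer isomorphism, $\ww$ is spanned by $e_1+ue_2$ in a suitable basis. Since $g$ fixes $e_1$ and adds a non-zero multiple of $e_1$ to $e_2$, we have $y\not\equiv1\pmod{u^2}$.

The eigenvector $\theta(s^{-p-1})$ is constant modulo $u^{p+1}$, and $g$ commutes with $\theta$. Hence $\theta$ maps $s^{-p-1}(y^{-p-1}-1)$ into $u^{p+1}\FF\br u$. Among the monomials $s^{-p-1}u^i$ with $1\le i\le p$, only a $p$-th power can therefore occur in this series, which forces $i=1$. So $y^{-p-1}\equiv1+\kappa u\pmod{u^{p+1}}$. Now raise both sides to the power $p-1$.
\end{proof}

\subsection{Classification}
A \emph{stable lattice} in $\KK_j$ is a non-zero closed $\GG$-stable subspace with leading exponents bounded above.

\begin{prop}\label{class}
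Every stable lattice $\Lambda$ is the closed span of the monomials $s^{(m,r)}$ with $m\le m_1$ on the first chain and $m\le m_2$ on the second, where $m_1\equiv m_2\equiv j\pmod 2$ and $|m_1-m_2|\le p+1$. If equality holds, then $\max(m_1,m_2)\equiv-1\pmod p$.
\end{prop}
\begin{proof}
The space $\Lambda$ is the sum of its eigenspaces. Let $f\in\Lambda$ be a monic eigenvector with leading exponent $e=(m,r)$. Then
$$gf-f\equiv s^e\bigl((1+\kappa u)^{e(p-1)}-1\bigr)\pmod{u^{p+1}\ww^e}.$$
If $r=1$, an eigencomponent of $gf-f$ has leading exponent $e^-$. If $r=p-1$, then $e(p-1)\equiv1-p(m+1)\pmod{p^2}$, and the right hand side is $s^e(\kappa u-(m+1)\kappa^pu^p)$. So, unless $m\equiv-1\pmod p$, an eigencomponent has leading exponent $(m-p+1,r)$. Applying this to the lattices $\theta^i\Lambda$ and using (E4), we find that $\Lambda$ contains eigenvectors with these leading exponents whatever $r$ is.

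Hence the leading exponents of $\Lambda$ are given by bounds $m_1\ge m_2$, say. We have $m_2\ge m_1-p+1$ unless $m_1\equiv-1\pmod p$, and in that case we use $m_1-2$ to get $m_2\ge m_1-p-1$. By (E2), the set of leading exponents in each eigenspace is closed under passing to smaller exponents. Since $\Lambda$ is closed, it is spanned by monomials.
\end{proof}

The \emph{top characters} $\beta_1,\beta_2$ of $\Lambda$ are the characters of its highest monomials on the two chains. By (E2) they are equal if and only if $|m_1-m_2|=p+1$. The top character of $\ww^t(l)$ is $z^{t+(p+1)l}$. Put
$$\deg\Lambda=\tfrac12(p-1)(m_1+m_2+p+3),\qquad\deg\ww^t(l)=t-1.$$

\begin{lem}\label{basic}
Let $\Lambda,\Lambda'\subset\KK_j$ be stable lattices.
\begin{itemize}
\item[(i)] $\Lambda$ is determined by its degree and the unordered pair $\{\beta_1,\beta_2\}$.
\item[(ii)] If $\deg\Lambda'\ge\deg\Lambda+p^2-1$, then $\Lambda\subset\Lambda'$.
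\item[(iii)] $\Lambda$ is stable under $u^p$ if and only if $|m_1-m_2|\le p-1$. In this case $\theta^i\Lambda=W_e$ for some $i$ and some $e$ prime to $p$, and $\deg\Lambda=(p-1)\lceil e/p\rceil$.
\item[(iv)] Suppose that $\Lambda\subset\Lambda'$ are stable under $u^p$ and that $\Lambda'/\Lambda$ is cyclic over $\FF[u^p]$. Then it contains at most one monomial from each chain.
\end{itemize}
\end{lem}
\begin{proof}
For (i), suppose that $\Lambda'$ has the same invariants. Then $m_1'-m_1=m_2-m_2'$ has absolute value at most $p+1$. If $\beta_1'=\beta_1$, it is divisible by $2(p+1)$ by (E2), so it is zero. If $\beta_1'=\beta_2$, then $m_1'-m_2$ is an odd multiple of $p+1$. It is also the average of $m_1-m_2$ and $m_1'-m_2'$, so these two differences are equal, and again $\Lambda=\Lambda'$.

Part (ii) holds because each $m_i$ is within $(p+1)/2$ of $(m_1+m_2)/2$. Part (iii) follows from (E3) and (E4), since for $e=(m,r)$ the bounds of $W_e$ are $m$ and $m+2r-p-1$.

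In (iv), the exponents of the quotient form a progression with difference $p(p-1)$. Two of them on the same chain would have values of $m$ at least $2(p-1)$ apart. But the exponents of the quotient on each chain are consecutive.
\end{proof}

\subsection{Sheaves}
Let $Y/\OO$ be a proper, geometrically connected modular curve of fine level prime to $p$. On the ordinary locus of $Y_k$ we have sheaves $\LL_j=\ww^j$ and $\KK_j=\LL_j/\Ker\theta$. A stable lattice $\Lambda$ extends $\KK_j$ to a sheaf on $Y_k$, again denoted by $\Lambda$: we require the expansion at every supersingular point to lie in $\Lambda$.

The Hecke operators away from $p$ act on the cohomology of $\Lambda$, because isogenies of degree prime to $p$ preserve formal groups. The twist $(l)$ multiplies $T_\ell$ by $\ell^l$, so that $\theta$ remains equivariant.

We have $W_e=\ww^e/(\ww^{e'})^p$ with $e'=e-\deg W_e$. Let $v_Y$ be the degree of the Hodge bundle on $Y$; there are $(p-1)v_Y$ supersingular points. For $F=\Lambda$ or $F=\ww^t(l)$, Riemann--Roch therefore gives
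\begin{equation}\label{RR}
\chi(Y_k,F)=v_Y\deg F+O(\text{number of cusps of }Y).
\end{equation}

\begin{lem}\label{vanish}
If $\deg\Lambda>0$ then $H^1(Y_k,\Lambda)=0$. If $\deg\Lambda<0$ and $|m_1-m_2|\le p-1$, then $H^0(Y_k,\Lambda)=0$.
\end{lem}
\begin{proof}
If $|m_1-m_2|=p+1$ and the degree is positive, then the degree is at least $p(p-1)$, and it suffices to treat the lattice obtained by removing the monomial with the largest $m$. So in both statements we may assume that $\Lambda=W_e$.

If $e\ge2$ then already $H^1(\ww^e)=0$. By Serre duality, the dual of $H^1(W_1)$ is the space of weight one cusp forms $f$ such that the Cartier operator kills $f\,dq/q$. Such an $f$ lies in $\theta\LL$, so its leading exponents are not $1$ modulo $p$. It therefore vanishes at all supersingular points, and hence is zero.

If $\deg W_e<0$ then $e\le-p-1$. In this case $\theta$ embeds $H^0(W_e)$ into the cusp forms of weight $e+p+1\le0$.
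\end{proof}

\section{Preliminaries on types and vector bundles}\label{bundles}

Twisting by a power of $\varepsilon\tilde\omega^{-1}$, where $\tilde\omega$ is the Teichm\"uller lift, we may assume from now on that $\w=(0,h)$. Put $d=d(\w,\tau)$, and define $j$ modulo $p-1$ by $\det\rho|_{I_{\Qp}}=\omega^{j-1}$.

Let $\pi:Y(p^n)\to Y_L$ be the cover of full level $p^n$, for $n$ large, and put $\EE=(\pi_*\ww^{h+1}\otimes\sigma)^K$. Here $\sigma$ is $\sigma(\tau)$ or its dual, according to one's conventions, so that the cuspidal eigensystems in $H^0(Y_L,\EE)$ are those of the given tame level which have type $(\w,\tau)$ at $p$, see \cite{Sa}.

\subsection{Restriction to the ordinary locus}
Let $B=TU$ be the Borel subgroup of $K$. For a smooth character $\chi$ of $T$, let $I_n(\chi)$ be the twist by $\chi$ of the permutation representation of $B$ on the affine line $\ZZ/p^n$. It has a basis of $U$-eigenvectors $e_m$, $m\in\ZZ/p^n$. For $n\geq1$ we have $I_n(\chi)=C_n(\chi)\oplus I_{n-1}(\chi)$, where $C_n(\chi)$ is irreducible and is spanned by the $e_m$ with $p\nmid m$.

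On the ordinary locus, the canonical subgroup reduces the structure group of $\pi$ to $B$. The bundle attached to $I_n(\chi)$ is the generic fibre of
$$\ww^{h+1}\otimes L_\chi\otimes\varphi^n_*\OO_Y,$$
where $\varphi$ is the canonical lift of Frobenius and $L_\chi$ is the line bundle given by the Igusa tower and the Weil pairing. We call this its \emph{standard lattice}. The vector $e_m$ corresponds to $q$-expansions with exponents in $m/p^n+\ZZ$. Since $U_p$ is integral, the standard lattice splits along $C_n\oplus I_{n-1}$.

The reduction of the standard lattice is $\varphi^n_*\LL_{j-2l}(l)$ for $I_n(\chi)$, where $l$ is determined by $\bar\chi$. For $C_n(\chi)$ it is $\varphi^n_*\KK_{j-2l}(l)$, which we identify with $\varphi^n_*\KK_j$ by $\theta^l$.

These constructions involve only the $p$-divisible group. They therefore make sense, $\GG$-equivariantly, over the \emph{boundary ring} at a supersingular point, by which we mean the $p$-adic completion of $W(\FF)\br u[1/u]$ with scalars extended by $\OO$. There $\varphi^n_*\LL$ is $\LL$ written in the variables $s_n=s^{1/p^n}$ and $u_n=u^{1/p^n}$. The results of \S\ref{lattices} apply to it, with $z$ replaced by $z_n=z^{p^n}$. The functor $\varphi_*$ does not change cohomology, and we often omit it.

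The restriction of $\sigma$ to $B$ is as follows:
\begin{itemize}
\item[(a)] $C_1\oplus I_0$, if $\tau$ is scalar; in this case we put $c=1$;
\item[(b)] $C_c\oplus I_{c-1}(\chi)\oplus I_{c-1}(\chi^w)$, if $\tau$ is a sum of two characters which extend to the Weil group and whose ratio has conductor $p^c>1$; here $w$ is the Weyl element;
\item[(c)] $C_n$, if $E(\tau)$ is the unramified quadratic field;
\item[(d)] $C_{n+1}\oplus C_n$, if $E(\tau)$ is ramified.
\end{itemize}
In (c) and (d), $\sigma$ is realized in the Kirillov model on functions supported on $p^{-n}\Zp^\times$, respectively on $p^{-n-1}\Zp^\times\cup p^{-n}\Zp^\times$, see \cite{Cas}.

In (b), $\sigma$ is induced from $K_0(p^c)$, and can be realized in two ways on functions on $\mathbb P^1(\ZZ/p^c)$, starting from either of $\chi$, $\chi^w$. In the first model the functions on the big cell form $I_c(\chi)=C_c\oplus I_{c-1}(\chi)$. Both summands are stable under the Iwahori subgroup. The functions on the small cell form the Iwahori span of the unique $B$-eigenline with character $\chi^w$, and this span has dimension $p^{c-1}$. It is therefore the subspace $I_{c-1}(\chi^w)$ of the second model. So the decomposition (b) is symmetric in the two models. We write $l_1,l_2$ for the twists attached to $\chi,\chi^w$. They depend only on $\bar\tau$, and they are equal modulo $p-1$ exactly when $\bar\tau$ is scalar.

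We number the summands $0,1,2$ in the order in which they are written.

\subsection{Integral models}
Let $\n=(n_i)$ be a tuple of integers indexed by the summands, and let $\epsilon_i$ be the unit vectors. As $Y$ is a regular surface, $\EE$ extends uniquely to a vector bundle $V(\n)$ which on the ordinary locus is the sum of the standard lattices multiplied by $\varpi^{-n_i}$. The Hecke operators away from $p$ act on its cohomology. Write $\bar V(\n)$ for its reduction, and put
$$P_i(\n)=V(\n)/V(\n-\epsilon_i).$$
This is the projection of $\bar V(\n)$ to the $i$-th summand. At each supersingular point it is given by the same $\GG$-stable lattice, which does not depend on $Y$. The intersection of $\bar V(\n)$ with the $i$-th summand is $P_i(\n+\epsilon_i)$.

Subtracting all the $\epsilon_i$ from $\n$ in some order gives a filtration of $\bar V(\n)$ with one graded piece in each summand. We call the resulting tuple of lattices a \emph{state}. Exchanging two consecutive indices $i,i'$ in the order changes the state by
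\begin{equation}\label{swap}
\frac{P_i(\n)}{P_i(\n-\epsilon_{i'})}\cong\frac{V(\n)}{V(\n-\epsilon_i)+V(\n-\epsilon_{i'})}\cong\frac{P_{i'}(\n)}{P_{i'}(\n-\epsilon_i)},
\end{equation}
where now $\n$ is the tuple reached before these two steps.

In cases (a) and (b) there is an extra operator. In case (a) put $x=u$. In case (b), the first model exhibits $\EE$ as the direct image of a line bundle on the curve of pairs $(A,C)$, where $A$ is an elliptic curve and $C\subset A$ is cyclic of order $p^c$. Near a supersingular point, let $x$ be multiplication by the function $u(A/pC)$. The second model gives an operator $x'$, for which the roles of the summands $1$ and $2$ are exchanged.

\begin{lem}\label{x}
The operator $x$ preserves each summand and its standard lattice. Modulo $\varpi$ it acts as $u_c^p$ on the summand $0$ and as $u_{c-1}$ on the summand $1$. Hence, in cases (a) and (b), $P_0(\n)$ is stable under $u_c^p$, and $P_i(\n)$ is of the form $\ww^t(l_i)$ for $i>0$.

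Suppose that $c\ge2$, and let $Q=\ww^t/\ww^{t'}$ be a quotient of $x$-stable lattices in the summand $2$. If $Q$ has length at least $2$, it is not cyclic over $\FF[x]$. If it has length $2$, then $xQ=0$.
\end{lem}
\begin{proof}
Case (a) is clear. In case (b), decompose according to the order $p^i$ of the intersection of $C$ with the canonical subgroup. For $i=0$ we obtain $I_c(\chi)$. There $x$ is a section of $\varphi^{c-1}_*\OO_Y$ which lifts $u_{c-1}$, and this settles the summands $0$ and $1$.

For dimension reasons, the parts with $i=1,\dots,c$ are the constituents $C_{c-1},\dots,C_1,I_0$ of the summand $2$. By Proposition \ref{class}, the reduction of each of them has no proper non-zero $\GG$-stable $\FF((u))$-subspace. So each has a unique $\GG$-stable lattice over the boundary ring, up to scalars. The functions of norm at most one on that part generate such a lattice from the standard one, and hence preserve the standard one. Applying the same argument to $x'$ proves the first paragraph.

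For $i=1$, the quotient of $A/pC$ by its canonical subgroup of order $p^{c-2}$ is the quotient of $A$ by its canonical subgroup of order $p$. Hence $x^{p^{c-2}}=u^p=u_{c-1}^{p^c}$ on the reduction $\KK$ of $C_{c-1}$. It follows that $xW_t$ has colength $p(p-1)$ in $W_t$. It is a stable lattice, because $\GG$ multiplies $x$ by units of $\FF\br x$.

Let $(m,r)$ be the largest exponent of $W_t$. The sum of the two bounds of $W_t$ is at most $2m+p-3$. By Proposition \ref{class}, both bounds of $xW_t$ are then at most $m-(p-1)^2\le m-4$. So neither of the two largest exponents of $W_t$ occurs in $xW_t$. This proves that $Q$ is not cyclic if its length is at least $3$.

If $Q$ has length $2$, then by comparing characters we see that $x$ can only map the line of $s^t$ to that of $s^{t-p+1}$. We have just excluded this, unless $p$ divides $t-p+1$. In that case $t=(m,p-1)$, and $f=\theta(s^{t-p-1})$ has leading exponent $t$. The element $xf$ lies in $\theta\LL$, and its class lies in $xW_t$. By (E4) its leading exponent is at most $p(m-4)+p(p+1)<t-p+1$. So $xf=0$ in $Q$.
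\end{proof}

The action of $\mu$ on the Tate module of the lift $u=0$ embeds $\mu$ into an unramified elliptic torus of $K$. We identify characters of $\mu$ with their Teichm\"uller lifts.

\begin{lem}\label{states}
\begin{itemize}
\item[(i)] The degrees of the members of a state add up to $d$.
\item[(ii)] For every state we have, on $\mu\setminus\Fp^\times$,
$$\frac{z^{h+1}\operatorname{tr}\sigma}{1-z^{1-p}}=\sum_\beta\frac{\beta}{1-z_{n(\beta)}^{1-p}}.$$
Here $\beta$ runs over the top characters of all members, and $n(\beta)=n$ if the member lies in $C_n$ or $I_n$.
\item[(iii)] If some coordinates of $\n$ tend to $-\infty$ and the others, among them $n_i$, stay fixed, then $\deg P_i(\n)\to-\infty$.
\end{itemize}
\end{lem}
\begin{proof}
We have $\chi(Y_k,\bar V(\n))=\chi(Y_L,\EE)=v_Yd+O(\text{number of cusps})$. Comparing with \eqref{RR} and letting the level grow gives (i).

For (ii), compute the Brauer character of $\bar V(\n)/u$ in two ways. The fibre at $u=0$ in characteristic zero gives $z^{h+1}\operatorname{tr}\sigma$. For a member $P$ of the state, the top characters of $uP$ are those of $P$ multiplied by $z^{1-p}$. By (E1) the character of $P/uP$ is therefore the sum of the geometric series $\beta(1-z^{1-p})/(1-z_{n(\beta)}^{1-p})$.

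For (iii), a local section of $\EE$ is an element of $(A_n[1/p]\otimes\sigma)^K$, where $A_n$ is the deformation ring of $\mathbb G$ with Drinfeld level $p^n$ structure. As $A_n$ is a domain, it embeds into the ring of the $B$-torsor over the boundary. Suppose that one component of a section vanishes on the boundary. Then the section takes values in a proper subspace of $\sigma$, and by $K$-invariance in all translates of that subspace. Since $\sigma$ is irreducible, the section is zero. So the completed stalks of the $V(\n)$ in (iii) have zero intersection. By Chevalley's lemma they tend to zero in the topology of the maximal ideal, which gives the assertion.
\end{proof}

\section{The setup}\label{setup}

Let $\rho_0$ be the semi-simplification of $\rho$.

\begin{lem}
There is a modular $\bar r:G_{\mathbb Q}\to\GL_2(k)$, absolutely irreducible on $G_{\mathbb Q(\zeta_p)}$ and with image of order prime to $p$, such that $\bar r|_{G_{\Qp}}\cong\rho_0$. Its conductor $N$ is odd, squarefree, and divisible by a prime $\ell_0\ge5$ with $\ell_0\not\equiv1\pmod p$.
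\end{lem}
\begin{proof}
Choose such an $\ell_0\ne p$. Let $F$ be an imaginary quadratic field whose discriminant is odd and divisible by $\ell_0$, and in which $p$ is split or inert according as $\rho_0$ is reducible or not. Then $\rho_0$ comes from a character $\chi_p$ of $(F\otimes\Qp)^\times$, of order $n$ say.

Let $\mathcal U=\OO_F[1/p]^\times$. By the Grunwald--Wang theorem, an element of $\mathcal U$ which is a $2n$-th power modulo almost all split primes is an $n$-th power. As $\mathcal U$ is finitely generated, there are finitely many split primes $\lambda$, above distinct rational primes not dividing $2p$, such that the kernel of $\mathcal U\to\prod k_\lambda^\times$ lies in $\mathcal U^n$. So $\chi_p^{-1}|_{\mathcal U}$ extends to $\prod k_\lambda^\times$. Add one more split prime, modulo which all elements of $\mathcal U$ are squares, together with its quadratic character. These characters and $\chi_p$ extend to an id\`ele class character which is unramified elsewhere. Its induction has the stated properties; irreducibility follows from the ramification at the last prime.
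\end{proof}

Let $Y$ be the quotient of $X_1(N)$ by the $p$-Sylow subgroup of $(\ZZ/N)^\times$. Its level is contained in $\Gamma_1(\ell_0)$, so it is fine. Let $\mm$ be the maximal ideal of the Hecke algebra away from $p$ given by $\bar r$. The lifts of $\bar r$ of this tame level are minimally ramified at $N$. We use the following known result.

\begin{thm}\label{lifts}
Every irreducible component of $\Spec R^{\square,\psi}_{\rho_0}(\w,\tau)[1/p]$ contains, up to unramified twist, a smooth point which comes from an eigenform in $H^0(Y_L,\EE)_\mm$.
\end{thm}
\begin{proof}
The main theorem of \cite{EGPZ} gives a lift of $\bar r$ which lies on the prescribed component at $p$ and is minimal elsewhere; see also \cite[\S8]{HP}. The lift is modular by \cite{Ki2}, \cite{Pa} and \cite{HT}. Its local component at $p$ is generic, so the point is smooth by \cite{Al}.
\end{proof}

\subsection{Patching}
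We use the Taylor--Wiles method for coherent cohomology \cite{CG}, with an ultrafilter as in \cite{GN}. We twist every Galois representation by the unique character congruent to $1$ which makes its determinant the Teichm\"uller lift $\psi_0$. Choose Taylor--Wiles sets $Q_n$ of a fixed size $q$. The corresponding deformation rings, minimal at $N$ and framed at $p$, are quotients of
$$R_\infty=R^{\square,\psi_0}_{\rho_0}\br{x_1,\dots,x_{q-1}}.$$
Let $\fa=\fa(\w,\tau)\subset R_\infty$ be the ideal defined by the type. If $R_\infty/\fa$ is non-zero, it is reduced and equidimensional of dimension $q+4$. This is also the dimension of the power series ring $S$ over $\OO$ in the $q$ diamond variables and the three framing variables.

Let $Y_{n,m}$ be the \'etale cover with group $(\ZZ/p^m)^q$ of the curve obtained from $Y$ by adding $\Gamma_0(Q_n)$-level structure. Let $F$ be one of the torsion sheaves built from the $\ww^t(l)$, the stable lattices and the $V(\n)$. Put
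$$H_i(F)=\varprojlim_m\ \operatorname*{ulim}_n\ \bigl(H^i(Y_{n,m},F)_{\mm_n}\bigr)^\vee,\qquad i=0,1,$$
with the framing variables adjoined, where $\mm_n$ is the usual maximal ideal above $\mm$. For $V=V(\n)$ put $H_i(V)=\varprojlim_r H_i(\varpi^{-r}V/V)$.

The deformation rings do act on these groups. Indeed, $H^0(F)$ consists of twisted Katz modular forms or of sections supported at supersingular points, and $H^1(F)$ is a quotient of a space of the latter kind. A sheaf of finite length supported at supersingular points is unchanged by tensoring with a sufficiently divisible power of $\ww$. Its sections are therefore a subquotient of a space of modular forms of large weight.

The construction gives finitely generated $R_\infty$-modules with the following standard properties.
\begin{itemize}
\item[(H1)] An exact sequence $0\to F'\to F\to F''\to0$ gives an exact sequence
$$0\to H_1(F'')\to H_1(F)\to H_1(F')\to H_0(F'')\to H_0(F)\to H_0(F')\to0.$$
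For $V\subset V'$, the sequence
$$H_1(V'/V)\to H_0(V')\to H_0(V)\to H_0(V'/V)\to0$$
is exact. In particular $H_0(V)/\varpi=H_0(\bar V)$.
\item[(H2)] $H_*(V)$ is the homology of a two term complex of finite free $S$-modules, which lifts the $\OO$-dual of $R\Gamma(Y,V)_\mm$. The same holds over $S/\varpi$ for sheaves $F$ killed by $\varpi$. So $H_i(F)=0$ if $H^i(Y,F)_\mm=0$. If $H^1(Y,F)_\mm=0$ then $H_0(F)$ is free over $S/\varpi$, and if $H^1(Y,\bar V)_\mm=0$ then $H_0(V)$ is free over $S$.
\end{itemize}

A section of a stable lattice $\Lambda\subset\KK_j$ is determined by its coefficients $a_m(f)=a_1(T_mf)$ with $p\nmid m$. All these $T_m$, including the $U_\ell$ for $\ell\mid NQ_n$, lie in the image of the deformation ring. Hence $a_1$ generates $H_0(\Lambda)$, and
$$H_0(\Lambda)=R_\infty/\fb(\Lambda)$$
for an ideal $\fb(\Lambda)$ containing $\varpi$. If $\Lambda\subset\Lambda'$ then $\fb(\Lambda')\subset\fb(\Lambda)$.

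\begin{prop}\label{ann}
Let $V=V(\n)$, and let $\pp$ be a prime of $R_\infty$ containing $\varpi$.
\begin{itemize}
\item[(i)] If $H_0(\bar V)_\pp$ is cyclic, then its annihilator is contained in $(\fa,\varpi)_\pp$.
\item[(ii)] If $H_0(V)_\pp$ is $S$-torsion free, then $\fa$ kills it. This is the case if $H_1(\bar V)_\pp=0$ and $H_0(\bar V)_\pp$ is $S/\varpi$-torsion free.
\end{itemize}
\end{prop}
\begin{proof}
Since $H^1(Y_L,\EE)=0$, some maximal minor $\delta\in S$ of the complex in (H2) has non-zero augmentation. At finite level the corresponding minor kills $H^1(V)$. So it maps $H^0(V\otimes L/\OO)$ into the image of the classical forms, which is killed by $\fa$. Therefore $\delta\fa H_0(V)=0$, and the first part of (ii) follows.

Under the second hypothesis of (ii), $\varpi$ is injective on $H_0(V)_\pp$, and the $S$-torsion submodule $T$ satisfies $T=\varpi T$. So $T=0$.

The module $H_0(V)[1/\delta]$ is projective over $S[1/\delta]$. Its support is thus a union of components of $\Spec(R_\infty/\fa)[1/\delta]$. It contains the points of Theorem \ref{lifts}, so it contains all components. As $R_\infty/\fa$ is reduced, the annihilator of $H_0(V)$ lies in $\fa$. In (i) the module $H_0(V)_\pp$ is cyclic by Nakayama's lemma, and the assertion follows.
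\end{proof}

\subsection{From $\rho_0$ to $\rho$}
If $\rho=\rho_0$, let $\pp$ be the maximal ideal of $R_\infty$. Otherwise, multiply the upper right entry of the triangular representation $\rho$ by a variable $y$. This gives a deformation $\rho_y$ of $\rho_0$ to $k\br y$. Let $\pp$ be the kernel of the resulting map $R_\infty\to k\br y$ which kills the $x_i$.

\begin{lem}\label{transfer}
If $(\fa(\w',\tau'),\varpi)_\pp\subset(\fa(\w,\tau),\varpi)_\pp$, then $Z_\rho(\w,\tau)\subset Z_\rho(\w',\tau')$.
\end{lem}
\begin{proof}
The variables $x_i$ can be removed by faithful flatness, so we may assume that $\rho\neq\rho_0$. Let $\mathcal X$ and $\mathcal X'$ be the special fibres of the potentially semi-stable stacks of the two types \cite[\S4.8]{EG2}. They are algebraic stacks of finite type over $k$, closed in the Emerton--Gee stack. Their versal rings are the special fibres of Kisin's rings without fixed determinant, which are obtained from ours by a universal unramified twist.

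If $\rho\notin\mathcal X$ there is nothing to prove. Otherwise the family $\rho_y$, which is defined over $k[y]$, factors through $\mathcal X$. So $\pp$ defines a point of the spectrum of the versal ring at $\rho_0$ which maps to $\rho$. Versal morphisms are flat. The hypothesis therefore says that the ideal of $\mathcal X\cap\mathcal X'$ in $\mathcal X$ vanishes in a neighbourhood of $\rho$. Now pull back to the versal ring at $\rho$.
\end{proof}

We call $F$ \emph{acyclic} if $H_0(F)_\pp=H_1(F)_\pp=0$. Let $\omega_2$ be a fundamental character of level two.

\begin{lem}\label{acyclic}
Suppose that $\End(\rho)=k$, that $3-p\le t\le p$, and that $\ww^t(l)$ is not acyclic. Then $t\ne1$. If $\rho$ is irreducible, its restriction to inertia contains $\omega_2^{t-1+(p+1)l}$. If $\rho$ is reducible, inertia acts by $\omega^l$ on its one dimensional quotient when $t\ge2$, and on its one dimensional subrepresentation when $t\le0$.
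\end{lem}
\begin{proof}
By Serre duality, $H_0$ and $H_1$ are patched from forms of weight $t$ and $2-t$ respectively. For $t=1$, the Galois representations with values in the Hecke algebras are unramified at $p$, see \cite{Wi}, \cite{CG}. Then $\rho$ would be a twist of an unramified representation, which contradicts $\End(\rho)=k$.

For $t\neq1$ the forms have weight between $2$ and $p$, and they lift to characteristic zero. So $\pp$, and hence $\rho$, lies on the crystalline locus with Hodge--Tate weights $\{l,l+t-1\}$. In this range a crystalline representation is either ordinary or has irreducible reduction containing $\omega_2^{t-1}\omega^l$, see \cite{BLZ}. This gives the assertion.
\end{proof}

\section{Combinatorial input}\label{polygons}

In this section we are in case (b). A \emph{point} is a pair $t=(t_1,t_2)$ of integers with $t_i+2l_i\equiv j\pmod{p-1}$. We measure lengths in units of $p-1$ in each coordinate. Put
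$$\nu=z_{c-1}^{1-p},\qquad\gamma_i(t)=z_{c-1}^{t_i+(p+1)l_i},$$
so that $\nu$ has order $p+1$. We call $t$ \emph{singular} if $\gamma_1(t)=\gamma_2(t)$, that is, if
\begin{equation}\label{sing}
t_1-t_2\equiv(p+1)(l_2-l_1)\pmod{p^2-1}.
\end{equation}
Otherwise we call it \emph{regular}. We say that a state $(\Lambda,\ww^{t_1}(l_1),\ww^{t_2}(l_2))$ lies over $t$.

\begin{lem}\label{over}
If a state lies over $t$, then $\{\nu\beta_1,\nu\beta_2\}=\{\gamma_1(t),\gamma_2(t)\}$ and $t$ is regular. The set of exponents of $\Lambda$ depends only on $d$, $t$, $l_1$ and $l_2$.
\end{lem}
\begin{proof}
Elements of $\mu\setminus\Fp^\times$ have no fixed points on $\mathbb P^1(\ZZ/p^c)$, so $\operatorname{tr}\sigma$ vanishes on them. Since $z_c^{1-p}=\nu^{-1}$, Lemma \ref{states}(ii) gives $\nu(\beta_1+\beta_2)=\gamma_1+\gamma_2$ there. On $\Fp^\times$ all four characters agree and $\nu$ is trivial, so the identity holds on all of $\mu$.

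As $\Lambda$ is stable under $u_c^p$, we have $\beta_1\ne\beta_2$, so $t$ is regular. The last assertion follows from $z_{c-1}=z_c^p$ and Lemmas \ref{states}(i) and \ref{basic}(i).
\end{proof}

Put $\delta_i(t)=t_i-1$ for $i=1,2$, and $\delta_0(t)=d-\delta_1(t)-\delta_2(t)$. The inequalities
$$\deg P_i(\n+\epsilon_i)\le\delta_i(t)\le\deg P_i(\n),\qquad i=0,1,2,$$
define a possibly degenerate hexagon $\mathcal P(\n)$. Its vertices are the points under the six states of $\bar V(\n)$. Its sides are horizontal, vertical or diagonal (of slope $-1$). They correspond to the modules \eqref{swap} for $\{i,i'\}=\{0,1\}$, $\{0,2\}$ and $\{1,2\}$ respectively, and the length of a side is the length of its module.

\begin{lem}\label{cover}
Every point $t$ lies in some $\mathcal P(\n)$.
\end{lem}
\begin{proof}
By \eqref{swap} there is a function $\Phi$ on $\ZZ^3$ such that
$$\Phi(\n)-\Phi(\n-\epsilon_i)=\deg P_i(\n)-\delta_i(t).$$
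By Lemma \ref{states}(i) it is invariant under translation by $(1,1,1)$. If $\Phi$ is maximal at $\n$, then $t\in\mathcal P(\n)$.

If the largest coordinate of $\n$ exceeds the other two by a large constant, then lowering it increases $\Phi$, by Lemma \ref{states}(iii). If not, and the smallest coordinate is far enough below the other two, then raising it increases $\Phi$, by parts (i) and (iii) of that lemma. Both moves decrease $\max n_i-\min n_i$. So the supremum of $\Phi$ is attained on a set which is finite modulo translation.
\end{proof}

The bound for $c=1$ below is a crude relative of the bounds on divided $\beta$-elements in \cite{MRW}.

\begin{lem}\label{sides}
\begin{itemize}
\item[(i)] A horizontal or vertical side has length at most $2$. If it has length $2$, its midpoint is singular.
\item[(ii)] Consider a diagonal side of length $\alpha>0$, and let $t^*$ be the coordinatewise maximum of its endpoints. Then $t^*$ is singular. If $\alpha\ge2$, then $c=1$ and $|t_1^*-t_2^*|>(p-1)\alpha+2p-3$.
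\end{itemize}
\end{lem}
\begin{proof}
The isomorphisms \eqref{swap} commute with $\GG$, $x$ and $x'$. The module of a horizontal side is a quotient of $\ww^{t_1}(l_1)$, where $t$ is the right endpoint, so it is cyclic over $\FF[x]$. By Lemma \ref{basic}(iv) its length is at most $2$. If the length is $2$, its characters are $\{\gamma_1(t),\nu\gamma_1(t)\}$, and they are also $\{\nu\beta_1,\nu\beta_2\}$. By Lemma \ref{over} we get $\gamma_2(t)=\nu\gamma_1(t)$, which says that the midpoint is singular. Vertical sides are treated with $x'$.

If $c\ge2$, then $\alpha=1$ by Lemma \ref{x}, and comparing characters shows that $t^*$ is singular.

Let $c=1$. Then \eqref{swap} is $u$-linear, so it matches the top characters, and again $t^*$ is singular. Put $D=t_1^*-t_2^*$. Then $p+1$ divides $D$, and $D\ne0$ because $l_1\not\equiv l_2$. The isomorphism is multiplication by an eigenvector $f$ with leading exponent $D$, and $f$ is fixed by $g$ modulo $u^\alpha\ww^D$.

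Let $\alpha_v$ be the supremum of the $\alpha$ for which an eigenvector with these two properties exists, for some $D$ with $v_p(D)=v$. Since $f\equiv s^D\pmod{u^{p+1}\ww^D}$ up to a scalar, Lemma \ref{g} gives $\alpha_0\le1$ and $\alpha_1\le p$.

For $v\ge2$, write $f=f_1^p+f_0$, where $f_0$ involves only exponents prime to $p$. Let $e$ be the leading exponent of $f_0$, if $f_0\neq0$. The proof of Proposition \ref{class} shows that $e^-$ occurs in $gf_0-f_0$, so $e^-\le D-\alpha(p-1)$. By (E1), $f_0\in u^{\alpha-p-2}\ww^D$. Hence $f_1^p$ is fixed modulo this lattice, and $\alpha_v\le p\alpha_{v-1}+p+2$. By induction,
$$(p-1)\alpha_v+p+2\le p^{v-1}(p^2+2)\qquad(v\ge1).$$
If $\alpha\ge2$ then $v\ge1$ and $|D|\ge p^v(p+1)$. So $|D|-(p-1)\alpha\ge p^{v-1}(p-2)+p+2\ge2p$.
\end{proof}

\begin{prop}\label{exist}
There is a state over every regular point $t$ with $|t_1-t_2|\le2p-3$.
\end{prop}
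\begin{proof}
Choose $\mathcal P=\mathcal P(\n)$ containing $t$, and suppose that $t$ is not a vertex. By Lemma \ref{sides}(i), $t$ is then in the interior of the smallest rectangle containing $\mathcal P$.

If $\mathcal P$ has no diagonal side, it is a square of side $2$. The midpoints of its top and right sides are then both singular, which is impossible since $\nu^2\ne1$.

Otherwise take a diagonal side, with $\alpha$ and $t^*$ as above. For a point $y$ put
$$o(y)=\frac{(y_1-y_2)-(t_1^*-t_2^*)}{p-1}.$$
Then $y$ is singular if and only if $p+1$ divides $o(y)$. The endpoints of the side have $o=\pm\alpha$. Let $\lambda\le2$ be the larger of the lengths of the two adjacent sides. As $t$ is interior to the rectangle, $|o(t)|\le\alpha+\lambda-2$.

If $\alpha\ge2$, this contradicts Lemma \ref{sides}(ii). If $\alpha=1$, an adjacent side of length $2$ would have a midpoint with $o=\pm2$, which is regular. So $\lambda\le1$, which gives $o(t)=0$, and $t$ is singular. This is again a contradiction.
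\end{proof}

\begin{prop}\label{hexagon}
Suppose that $l_1\equiv l_2$ and that $t$ is singular. Then some $\bar V(\n)$ has states over both of the points $(t_1\pm(p-1),t_2)$. Up to rescaling the three summands, this $\bar V(\n)$ is the direct image under $\varphi^{c-1}$ of a sheaf which depends only on $d$, $t$ and $l_1$.
\end{prop}
\begin{proof}
Here $c\ge2$. The two identifications of the summand $0$, with $C_c(\chi)$ and with $C_c(\chi^w)$, differ by a scalar and by multiplying $e_m$ by a character of $m$ of $p$-power order. So $x'$, like $x$, acts on the reduction of this summand as $u_c^p$. The module of a horizontal side of length $2$ would thus be cyclic over $\FF[x']$, and also killed by $x'$ by Lemma \ref{x}. The same argument applies to vertical sides. So all sides have length at most $1$.

Choose $\mathcal P(\n)$ containing $t$. Since $t$ is not a vertex, all six sides have length $1$ and $t$ is the centre. This gives the first assertion. By Lemma \ref{over} it also determines the lattices $P_i(\n)$ and $P_i(\n+\epsilon_i)$.

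The quotients $Q_i=P_i(\n)/P_i(\n+\epsilon_i)$ have length $2$. The image of $\bar V(\n)$ in $Q_0\oplus Q_1\oplus Q_2$ has length $3$ and meets each $Q_i$ trivially. Choose an eigenvector $v=(v_0,v_1,v_2)$ in the image such that $v_1$ generates $Q_1$. By Lemma \ref{x},
$$xv=(u_c^pv_0,\ u_{c-1}v_1,\ 0),\qquad x'v=(u_c^pv_0,\ 0,\ u_{c-1}v_2).$$
The first formula forces $u_c^pv_0\ne0$, and then the second forces $u_{c-1}v_2\ne0$. So $v$, $xv$, $x'v$ is a basis of the image. Each $v_i$ is determined up to a scalar by its character.
\end{proof}

\begin{lem}\label{choose}
Suppose that $\End(\rho)=k$. There is a point $t\in[3-p,p]^2$ such that both $\ww^{t_i}(l_i)$ are acyclic. If $l_1\not\equiv l_2$, we may take $t$ to be regular.
\end{lem}
\begin{proof}
We use Lemma \ref{acyclic} throughout. Let $J\in[2,p]$ satisfy $J+2l_i\equiv j$, and suppose that neither $\ww^J(l_i)$ nor $\ww^{J-p+1}(l_i)$ is acyclic. Then $J\ne p$. If $\rho$ is reducible, its determinant on inertia is $\omega^{2l_i}$, which forces $J=p$. If $\rho$ is irreducible, then $\omega_2^{J-1}$ and $\omega_2^{J-p}$ are conjugate, so $p+1$ divides $J$. Both are impossible. This proves the first assertion.

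Suppose that $l_1\not\equiv l_2$ and that the point found is singular. By \eqref{sing} we may assume that $t_1-t_2=p+1$ and $l_2=l_1+1$. Then $4\le t_1\le p$. The points $(t_1-p+1,t_2)$ and $(t_1,t_2+p-1)$ are regular and lie in the required range. So we are done unless neither $\ww^{t_1-p+1}(l_1)$ nor $\ww^{t_2+p-1}(l_2)$ is acyclic.

In that case, if $\rho$ is reducible then its determinant on inertia is $\omega^{l_1+l_2}$, so $t_1\equiv2\pmod{p-1}$. If $\rho$ is irreducible, then the characters $\omega_2^{e\pm(p-1)}$ with $e=t_1-1+(p+1)l_1$ are conjugate, so $t_1\equiv1\pmod{p+1}$. Both are impossible.
\end{proof}

\section{Proof of the theorem}\label{proof}

We first prove part (ii), then part (i), and then the last assertion. If $\tau$ is scalar, or if both types are in case (b) with $c=1$, then the hypotheses of (ii) say that the types differ by a twist congruent to $1$. In these cases there is nothing to prove.

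\subsection{Unramified supercuspidal case}\label{unram}
Here $\bar V=\varphi^n_*\Lambda$ for a stable lattice $\Lambda$ of degree $d>0$. By Lemma \ref{vanish}, (H2) and Proposition \ref{ann},
\begin{equation}\label{ab}
(\fa,\varpi)=\fb(\Lambda).
\end{equation}
The construction of $\sigma$ in \cite[\S\S6, 19, 22]{BH} gives $\operatorname{tr}\sigma=(-1)^n(\xi+\xi^p)$ on $\mu\setminus\Fp^\times$. Here $\xi$ is the tame part of the character of $\OO_{E(\tau)}^\times$ defining $\sigma$, so that $\{\xi,\xi^p\}$ depends only on $\bar\tau$, see \cite[\S34]{BH}.

By Lemma \ref{states}(ii), the top characters of $\Lambda$ are
$$z_n^{hp^n+1}\xi\qquad\text{and}\qquad z_n^{hp^n+1}\xi^p.$$
For odd $n$ this uses $(1-z^{p-1})/(1-z^{1-p})=-z^{p-1}$. Since $hp^n=pd/(p-1)$, Lemma \ref{basic}(i) shows that $\Lambda$ depends only on $d$ and $\bar\tau$. Now (ii) follows from \eqref{ab} and Lemma \ref{transfer}.

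Explicitly, write $\xi=z_n^{i+(p+1)l}$ with $0\le i\le p+1$, and put $M=d/(p-1)$. The highest exponents of $\Lambda$ on the two chains are
\begin{equation}\label{explicit}
(M-1-i,\ 1+i+l)\qquad\text{and}\qquad(M-p-2+i,\ 2+l).
\end{equation}

\subsection{Ramified supercuspidal case}\label{ram}
Let $\eta$ be the quadratic character of $\Qp^\times$ attached to $E(\tau)$. Multiplication by $\eta$ in the Kirillov model is an isomorphism $\sigma\cong\sigma\otimes\eta\circ\det$. Up to a common scalar, it multiplies $e_m\in C_n$ by $\eta(m)$ and $e_m\in C_{n+1}$ by $\eta(p)\eta(m)$. So it preserves each $V(\n)$, and $\bar V(\n)$ is stable under
\begin{equation}\label{inv}
\bigl(\eta(p)\theta^{(p-1)/2},\ \theta^{(p-1)/2}\bigr).
\end{equation}
By (E1) and (E4), every $P_i(\n)$ has $m_1=m_2$. It is therefore determined by its degree, which lies in a class modulo $2(p-1)$ depending only on $j$.

\begin{lem}\label{two}
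In this case the module \eqref{swap} has length $0$ or $2$.
\end{lem}
\begin{proof}
Let its length be $2\lambda$. Let $X\in\FF[\GG]$ be the element which sends an eigenvector $f$ with character $\beta$ to the component of $gf$ with character $\beta z_n^{1-p}$. On $C_n$ it replaces a leading exponent $e$ by $e^-$, by the proof of Proposition \ref{class}. So it has rank at least $2\lambda-2$ on the module.

On $C_{n+1}$ we have $z_n^{1-p}=z_{n+1}^{p-1}$, so $X$ changes $m$ by an integer congruent to $2$ modulo $p+1$. It cannot increase $m$, because the lattices with $m_1=m_2$ are of the form $\theta^iW_e$ and hence stable. So it lowers $m$ by at least $p-1\ge4$, and its rank is at most $\max(0,2\lambda-4)$. Thus $\lambda\le1$.
\end{proof}

Fix $n_0=0$ and let $n_1$ increase. By Lemmas \ref{states} and \ref{two}, $\deg P_1(\n)$ decreases through all the values in its class. Let $V=V(\n)$ be the last bundle for which this degree is non-negative, and let $V^\circ\subset V$ be the last one for which it is positive.

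The kernel of $\bar V\to P_0(\n)$ has negative degree, so $H_0(\bar V)$ is cyclic by Lemma \ref{vanish}. Since $d\ge p^2-1>2(p-1)$, the sheaf $\bar V^\circ$ has a state whose members both have positive degree. So $H_0(V^\circ)$ is free over $S$.

We claim that $H_1(V/V^\circ)=0$. The graded pieces of $V/V^\circ$ have degree $0$ and $m_1=m_2$, so they are twists of $W_e$ with $e=(1-p)/2$. We have $W_e=\ww^e/(\ww^e)^p$. By Serre duality, $H_1$ of such a piece is the kernel of $T_p$ on the patched module $M'$ of mod $p$ cusp forms of weight $(p+3)/2$, suitably twisted. If $\rho_0$ is reducible, these forms are ordinary and $T_p$ is invertible. Suppose that $\rho_0$ is irreducible and $M'\ne0$. By Fontaine--Laffaille theory the crystalline deformation ring is a power series ring, and $T_p$ acts, up to a unit, as one of the variables; see \cite[\S2]{six}. The module $M'$ is maximal Cohen--Macaulay, and hence free, over the reduction of this ring with the $x_i$ adjoined. So $T_p$ is injective, which proves the claim.

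By (H1), $H_0(V)$ embeds into $H_0(V^\circ)$. Proposition \ref{ann} now shows that $(\fa,\varpi)$ is the annihilator of $H_0(\bar V)$.

The four lattices $P_i(\n)$ and $P_i(\n+\epsilon_i)$ are determined by $d$ and $j$. The sheaf $\bar V$ is given by the graph of an isomorphism between their two quotients of length $2$. Each quotient consists of two distinct eigenlines, which $\theta^{(p-1)/2}$ exchanges. By \eqref{inv}, the isomorphism is determined up to a scalar by $\eta(p)$. So, up to rescaling a summand and omitting $\varphi^n_*$, the sheaf $\bar V$ depends only on $d$, $j$ and $E(\tau)$. The same is then true of $(\fa,\varpi)$, and (ii) follows from Lemma \ref{transfer}.

\subsection{Principal series case}
We may assume that $d\ge p(p+1)$. Choose $t$ as in Lemma \ref{choose}. The same $t$ serves for both types.

Suppose that $t$ is regular. By Proposition \ref{exist}, some $\bar V$ has a state over $t$. Its member $\Lambda$ has degree at least $d-2(p-1)>0$, and its other members are acyclic. Hence $H_*(\bar V)_\pp\cong H_*(\Lambda)_\pp$. Both parts of Proposition \ref{ann} apply, and give
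\begin{equation}\label{abp}
(\fa,\varpi)_\pp=\fb(\Lambda)_\pp.
\end{equation}
By Lemma \ref{over}, $\Lambda$ is the same for both types.

Suppose that $t$ is singular, so that $l_1\equiv l_2$. Take $\bar V$ as in Proposition \ref{hexagon}. The module $H_0(\ww^{t_1-p+1}(l_1))_\pp$ is a quotient of $H_0(\ww^{t_1}(l_1))_\pp=0$. So the state over $(t_1-p+1,t_2)$ shows that $H_0(\bar V)_\pp$ is cyclic.

The sheaf $\ww^{t_1+p-1}(l_1)$ is an extension of a skyscraper sheaf by an acyclic one. So for each member of the state over $(t_1+p-1,t_2)$, after localizing at $\pp$, $H_1$ vanishes and $H_0$ is $S/\varpi$-torsion free. The same then holds for $\bar V$. By Proposition \ref{ann}, $(\fa,\varpi)_\pp$ is the annihilator of $H_0(\bar V)_\pp$. By Proposition \ref{hexagon} it is the same for both types.

In both cases Lemma \ref{transfer} applies. This completes the proof of (ii).

\begin{remar}
By \eqref{explicit}, every $u^p$-stable lattice of positive degree comes from a tame cuspidal type. So \eqref{ab} and \eqref{abp} also compare types with different $E(\tau)$. Namely, suppose that $\End(\rho)=k$, that $\tau$ is a principal series type with $\bar\tau$ non-scalar, and that $d>2(p-1)$. Then $Z_\rho(\w,\tau)=Z_\rho(\w',\tau')$ for a tame cuspidal $\tau'$ and a weight $\w'$ with $|d(\w',\tau')-d|\le2(p-1)$. Here $(\w',\tau')$ depends on $\rho$.
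\end{remar}

\subsection{Inclusions}
We claim that every type has two states with the following properties. In the first, all members outside the summand $0$ have $H^1(Y,\cdot)_\mm=0$. In the second, they all have $H^0(Y,\cdot)_\mm=0$. In both, the sum of their degrees has absolute value at most $3(p-1)$.

In case (c) there is nothing to check. In case (d) use \S\ref{ram} and Lemma \ref{vanish}. In case (a) the modules \eqref{swap} are cyclic over $\FF[x]$, so they have length at most $2$ by Lemma \ref{basic}(iv). By Lemma \ref{states} there are then states containing $\ww^t(l_1)$ with $2\le t\le2p-1$, and with $3-2p\le t\le0$.

In case (b), take the unique points in $[2,p]^2$ and in $[2-p,0]^2$. By \eqref{sing}, such a point can be singular only if $t_1=t_2$. In that event, move $t_1$ by $p-1$ away from $1$. Then apply Proposition \ref{exist}. This proves the claim.

Let $\Lambda^+$ be the member in the summand $0$ of the second state for $(\w,\tau)$. By (H1), $H_0(\bar V)$ is a quotient of $H_0(\Lambda^+)$. So $\fb(\Lambda^+)\subset(\fa(\w,\tau),\varpi)$ by Proposition \ref{ann}(i).

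Let $\Lambda^-$ be the member in the summand $0$ of the first state for $(\w',\tau')$, and let $V'$ be the corresponding bundle. The degree of $\Lambda^-$ is positive, so $H_0(V')$ is free over $S$, and $H_0(\Lambda^-)$ is a subquotient of it. So $\fa(\w',\tau')\subset\fb(\Lambda^-)$ by Proposition \ref{ann}(ii).

Under the hypothesis of (i),
$$\deg\Lambda^--\deg\Lambda^+\ge(p-1)(p+7)-6(p-1)=p^2-1.$$
Hence $\Lambda^+\subset\Lambda^-$ by Lemma \ref{basic}(ii), and
$$(\fa(\w',\tau'),\varpi)\subset\fb(\Lambda^-)\subset\fb(\Lambda^+)\subset(\fa(\w,\tau),\varpi).$$
Part (i) follows from Lemma \ref{transfer}.

\subsection{An example}
Let $\w=\w'=(0,p+1)$. Let $\tau$ and $\tau'$ be the tame cuspidal types with $(i,l)=(\frac{p+1}2,0)$ and $(i,l)=(\frac{p+5}2,-1)$, in the notation of \S\ref{unram}. Their central characters agree. The character of a cuspidal representation of $\GL_2(\Fp)$ vanishes on split regular elements, and the Brauer character of $\Sym^p$ vanishes on elliptic elements. Hence $\overline{\sigma(\w,\tau)}\cong\overline{\sigma(\w,\tau')}$.

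By \eqref{explicit}, the corresponding lattices $\Lambda$ and $\Lambda'$ have bounds $\{\frac{p-1}2,\frac{p-1}2\}$ and $\{\frac{p-5}2,\frac{p+3}2\}$. So $F=\Lambda/(\Lambda\cap\Lambda')$ is given by a single monomial $s^e$. Its exponent satisfies $e\equiv t+(p+1)l_0\pmod{p^2-1}$ for some $l_0$, where $t=(p+3)/2$. Thus $F\cong\ww^t(l_0)/\ww^{t-p+1}(l_0)$.

Take $\rho$ irreducible and containing $\omega_2^{e-1}$ on inertia. By the weight part of Serre's conjecture \cite{Ed}, $H^0(Y,\ww^t(l_0))_\mm\ne0$. Since $t-p+1\le0$, this space embeds into $H^0(Y,F)_\mm$, so $H_0(F)\ne0$. As $\Lambda\cap\Lambda'$ has positive degree, (H1) gives $\fb(\Lambda\cap\Lambda')\ne\fb(\Lambda)$.

On the other hand, the sequence $0\to\Lambda\cap\Lambda'\to\Lambda\oplus\Lambda'\to\Lambda+\Lambda'\to0$ gives $\fb(\Lambda\cap\Lambda')=\fb(\Lambda)+\fb(\Lambda')$. Hence $\fb(\Lambda)\ne\fb(\Lambda')$, and $Z_\rho(\w,\tau)\ne Z_\rho(\w,\tau')$ by \eqref{ab}. This finishes the proof of Theorem \ref{main}.

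\begin{thebibliography}{99}
\bibitem{Al} P. Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).
\bibitem{An} J. An, \emph{Irreducible components of crystabelline deformation rings: the wildly ramified case}, arXiv:2610.16225.
\bibitem{Ba1} C. Bao, \emph{Applications of patching the coherent cohomology of modular curves}, arXiv:2604.12830.
\bibitem{Ba2} C. Bao, \emph{Computing crystalline deformation rings via the Taylor--Wiles--Kisin patching method}, preprint.
\bibitem{BLZ} L. Berger, H. Li, H. Zhu, \emph{Construction of some families of 2-dimensional crystalline representations}, Math. Ann. 329 (2004).
\bibitem{BM} C. Breuil, A. M\'ezard, \emph{Multiplicit\'es modulaires et repr\'esentations de $\GL_2(\Zp)$ et de $\mathrm{Gal}(\overline{\mathbb Q}_p/\Qp)$ en $\ell=p$}, with an appendix by G. Henniart, Duke Math. J. 115 (2002).
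\bibitem{BH} C. Bushnell, G. Henniart, \emph{The local Langlands conjecture for $\GL(2)$}, Springer, 2006.
\bibitem{Ca} F. Calegari, \emph{Non-minimal modularity lifting in weight one}, arXiv:1502.00029.
\bibitem{CG} F. Calegari, D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).
\bibitem{six} A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Pa\v{s}k\=unas, S. W. Shin, \emph{Patching and the $p$-adic Langlands program for $\GL_2(\Qp)$}, Compos. Math. 154 (2018).
\bibitem{Cas} W. Casselman, \emph{The restriction of a representation of $\GL_2(k)$ to $\GL_2(\mathfrak o)$}, Math. Ann. 206 (1973).
\bibitem{Ed} B. Edixhoven, \emph{The weight in Serre's conjectures on modular forms}, Invent. Math. 109 (1992).
\bibitem{EG1} M. Emerton, T. Gee, \emph{A geometric perspective on the Breuil--M\'ezard conjecture}, J. Inst. Math. Jussieu 13 (2014).
\bibitem{EG2} M. Emerton, T. Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Studies 215, 2023.
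\bibitem{EGPZ} M. Emerton, T. Gee, L. Pan, X. Zhu, \emph{Prescribed lifts of 2-dimensional representations}, arXiv:2606.25485.
\bibitem{GN} T. Gee, J. Newton, \emph{Patching and the completed homology of locally symmetric spaces}, arXiv:1609.06965.
\bibitem{GH} B. Gross, M. Hopkins, \emph{Equivariant vector bundles on the Lubin--Tate moduli space}, Contemp. Math. 158 (1994).
\bibitem{Ho} S. Howe, \emph{The completed Kirillov model and local-global compatibility for functions on Igusa varieties}, arXiv:2506.24089.
\bibitem{HP} Y. Hu, V. Pa\v{s}k\=unas, \emph{On crystabelline deformation rings of $\mathrm{Gal}(\overline{\mathbb Q}_p/\Qp)$}, with an appendix by J. Shotton, Math. Ann. 373 (2019).
\bibitem{HT} Y. Hu, F. Tan, \emph{The Breuil--M\'ezard conjecture for non-scalar split residual representations}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
\bibitem{Ka} N. Katz, \emph{A result on modular forms in characteristic $p$}, Lecture Notes in Math. 601, 1977.
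\bibitem{Ki1} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
\bibitem{Ki2} M. Kisin, \emph{The Fontaine--Mazur conjecture for $\GL_2$}, J. Amer. Math. Soc. 22 (2009).
\bibitem{La} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).
\bibitem{MRW} H. Miller, D. Ravenel, W. S. Wilson, \emph{Periodic phenomena in the Adams--Novikov spectral sequence}, Ann. of Math. 106 (1977).
\bibitem{Pa} V. Pa\v{s}k\=unas, \emph{On the Breuil--M\'ezard conjecture}, Duke Math. J. 164 (2015).
\bibitem{Sa} T. Saito, \emph{Modular forms and $p$-adic Hodge theory}, Invent. Math. 129 (1997).
\bibitem{Se} J.-P. Serre, \emph{Two letters on quaternions and modular forms (mod $p$)}, Israel J. Math. 95 (1996).
\bibitem{Tu} S.-N. Tung, \emph{On the automorphy of 2-dimensional potentially semistable deformations of $G_{\Qp}$}, Algebra Number Theory 15 (2021); \emph{On the modularity of 2-adic potentially semi-stable deformation rings}, arXiv:1908.06174.
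\bibitem{Wi} G. Wiese, \emph{On Galois representations of weight one}, Doc. Math. 19 (2014).
\end{thebibliography}
\end{document}
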